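\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corol}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{exam}[theorem]{Example}

\theoremstyle{remark}
\newtheorem{remk}[theorem]{Remark}

\numberwithin{equation}{section}

\DeclareMathOperator{\br}{Br}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\nm}{N}
\DeclareMathOperator{\gal}{Gal}

\def\rH{\mathrm H}
\def\kO{\mathcal O}  \def\kI{\mathcal I}
\def\hO{\widehat{\mathcal O}}
\def\gm{\mathfrak m} \def\gp{\mathfrak p} \def\gq{\mathfrak q}
\def\mZ{\mathbb Z}   \def\mQ{\mathbb Q}   \def\mN{\mathbb N}
\def\mF{\mathbb F}   \def\fC{\mathbf C}
\def\al{\alpha}      \def\be{\beta}       \def\ga{\gamma}
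\def\eps{\varepsilon}\def\la{\lambda}     \def\La{\Lambda}
\def\om{\omega}      \def\vi{\varphi}     \def\ka{\kappa}

\title[Division algebras over surface singularities]{On cyclicity of division algebras
over surface singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
 Let $R$ be an excellent henselian local domain of dimension two with algebraically closed residue
 field. Division algebras over its fraction field are known to be cyclic when their degree is prime
 to the residue characteristic. We prove that they are cyclic in all degrees if and only if $R$
 contains a field. In mixed characteristic we exhibit Brauer classes which no cyclic extension splits.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

 A central division algebra is \emph{cyclic} if one of its maximal subfields is a cyclic Galois
 extension of the centre. All division algebras over local and global fields are cyclic, and surface
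 singularities provide another class of fields with similar behaviour. Let $K$ be the fraction field
 of an excellent henselian local domain $R$ of dimension two with algebraically closed residue field
 $k$. In characteristic zero Artin \cite{art} proved that period equals index over $K$, and Ford and
 Saltman \cite{fs} proved that all division algebras over $K$ are cyclic. Colliot-Th\'el\`ene,
 Ojanguren and Parimala \cite{cop} obtained cyclicity for every $R$, provided that the degree is
 prime to the characteristic of $k$. Related results in prime degree, under the same restriction,
 are due to Saltman \cite{sal} for $p$-adic curves and to Hu \cite{hu} for finite $k$. All these
 proofs depend on the ramification being tame. In the wild case there are period--index bounds for
 function fields of curves over complete discretely valued fields \cite{ps,zh}. On the negative
 side, non-cyclic $p$-algebras exist over suitable fields of characteristic $p$ \cite{as}, and
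 non-cyclic algebras exist over $\mQ_2((t))$ \cite{bru}. We know of no result which decides whether
 the restriction on the degree in \cite{cop} is necessary.

 Here we decide this for every $R$: \emph{all central division algebras over $K$ are cyclic if and
 only if $R$ contains a field} (Theorem~\ref{main}). In characteristic $p$ we construct a cyclic
 splitting field near each point of the exceptional curve of a resolution and then glue these fields
 (Section~3). The gluing rests on a chain lemma for symbols, proved in Section~2. The use of leading
 terms of differential forms and of blow-ups follows Kato's theory of Swan conductors
 \cite{ka1,ka2}, and the local fields are those of field patching \cite{hhk}. In mixed
 characteristic (Section~4) we attach to a character a Hodge--Tate weight and show that the
 derivative of this weight is bounded independently of the character. It follows that a certain sum
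 of two cyclic classes has no cyclic splitting field of any degree (Theorem~\ref{noncyc}). Section~5
 contains two examples, one of them over a $C_2$ field.

\section{Preliminaries}
\label{sec1}

 Division algebras are central and of finite dimension. For a character $\chi\in\rH^1(F,\mQ/\mZ)$
 of a field $F$ and $f\in F^*$ we denote by $(\chi,f)\in\br F$ the class of the corresponding cyclic
 algebra. A class has a cyclic splitting field if and only if it is of this form. We put
 $\mN=\{0,1,2,\dots\}$.

\begin{defin}\label{germ}
 A \emph{surface germ} is an excellent henselian local domain $R$ of dimension two whose residue
 field $k$ is algebraically closed. Its fraction field is always denoted by $K$.
\end{defin}

 The integral closure of $R$ in a finite extension of $K$ is again a surface germ, and it is complete
 if $R$ is. In particular, we may and do suppose that $R$ is normal.

\begin{theorem}[\cite{fs}, {\cite[Theorem 2.1]{cop}}]\label{tame}
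 A division algebra over $K$ whose degree is invertible in $k$ is cyclic.
\end{theorem}

 A \emph{model} of $K$ is a regular scheme $Y$, projective and birational over $\spec R$, whose
 reduced closed fibre $E$ is a curve with regular components and normal crossings. Models exist by
 \cite{lip}. A point of codimension one of $Y$ is either the generic point of a component of $E$ or
 is \emph{horizontal}. The closure of a horizontal point is finite over $R$, so it contains exactly
 one closed point. For $\xi\in Y$ we denote by $\hO_\xi$ the completion of $\kO_\xi=\kO_{Y,\xi}$ and
 by $K_\xi$ the fraction field of $\hO_\xi$.

 Let $\eta$ be the generic point of a component of $E$ and $P$ be a closed point of this component.
 Then $\eta$ defines a discrete valuation $v_\eta$ on $K_P$. We denote the completion by
 $K_{P,\eta}$. It contains both $K_P$ and $K_\eta$, and its residue field is isomorphic to $k((x))$.

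\begin{lemma}\label{local}
 Let $R$ be complete and $Y$ be a model.
 \begin{enumerate}
 \item If $P$ is a closed point, every prime of height one in $\hO_P$ is extended from $\kO_P$. If
 $\gp\subset\kO_P$ is horizontal, the rings $\kO_P/\gp^n$ are complete.
 \item Let $L/K$ be a finite separable extension and $\al\in\br K$. If $L\otimes_KK_\xi$ splits
 $\al$ for every point $\xi\in E$, closed or not, then $L$ splits $\al$.
 \end{enumerate}
\end{lemma}
\begin{proof}
 (1) The rings $\kO_P/\gp^n$ are finite over $R$, hence complete. Let $\gq\subset\hO_P$ have height
 one. If it contains the maximal ideal of $R$, it is the ideal of a component of $E$. Otherwise
 $\hO_P/\gq$ is finite over $R$ and has dimension one, so $\gp=\gq\cap\kO_P$ is horizontal. As
 $\kO_P/\gp$ is complete, $\gq=\gp\hO_P$.

 (2) Choose a model $Y'$ of $L$ which maps to $Y$. Let $\xi'\in Y'$ have codimension one, and let
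 $\xi$ be its image in $Y$. If $\xi$ is the generic point of a component of $E$, then
 $L_{\xi'}\supset K_\xi$. If $\xi$ is horizontal with the closed point $P$, then
 $L_{\xi'}\supset K_\xi\supset K_P$ by (1). If $\xi$ is closed, the valuation induced on $K$ belongs
 to a curve obtained by finitely many blow-ups of closed points. These commute with completion, so
 again $L_{\xi'}\supset K_\xi$. Thus every $L_{\xi'}$ splits $\al$, and $\al_L$ extends to every
 point of codimension one of $Y'$. By purity for regular surfaces \cite{gro}, $\al_L\in\br Y'$. This
 group is zero, including its part of order divisible by the residue characteristic
 \cite[Theorem~1.8 and Corollary~1.10]{cop}.
\end{proof}

 Let now $F$ be a field of characteristic $p>0$ and $\wp(a)=a^p-a$. For $b\in F$ and $f\in F^*$ the
 \emph{symbol} $[b,f)$ is the class of the algebra with generators $z,y$ and relations $z^p-z=b$,
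 $y^p=f$, $yz=(z+1)y$. We write $\dlog f=df/f$. The rule $b\dlog f\mapsto[b,f)$ defines a surjective
 homomorphism
 \[
  \Omega^1_F\to\br(F)[p],\qquad\theta\mapsto[\theta],
 \]
 which vanishes on exact forms and on the forms $\wp(a)\dlog f$ \cite[Theorem~9.2.4]{gs}. Let $\nm_b$
 be the norm of the algebra $F[z]/(z^p-z-b)$. We use two classical criteria:
 \begin{align}
  [b,f)=0\ &\Longleftrightarrow\ f=\nm_b(h)\ \text{ for some } h,\label{crit1}\\
  [b,f)=0\ &\Longleftrightarrow\ \textstyle b=\sum_{l=0}^{p-1}c_l^pf^l-c_0\
   \text{ for some } c_l\in F.\label{crit2}
 \end{align}
 We recall the reason for the second one. Such elements $b$ give trivial symbols, since
 $c^pf^l\dlog f$ is exact for $0<l<p$. If $f\in F^p$, every $b$ has this form. If $f\notin F^p$ and
 the algebra is split, it acts on the field $F(y)$, and $-z$ acts as $D+c$, where $D=y\,d/dy$ and
 $c=\sum c_ly^l$. Jacobson's formula then gives $-b=c^p+D^{p-1}(c)-c=c^p-c_0$.

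\begin{defin}\label{moves}
 The following transformations of pairs $(b,f)\in F\times F^*$ are called \emph{moves}. All sums are
 over $0\le l<p$, and $c_l\in F$.
 \begin{itemize}
 \item[(A)] $(b,f)\mapsto\big(b,\,f\nm_b(h)\big)$, where $h=\sum c_lz^l$ and $\nm_b(h)\ne0$.
 \item[(B)] $(b,f)\mapsto\big(b+\sum c_l^pf^l-c_0,\,f\big)$.
 \item[(C)] $(b,f)\mapsto(bg/g',\,g)$, where $g=\sum c_l^pf^l$, $g'=\sum lc_l^pf^l$ and $gg'\ne0$.
 \end{itemize}
\end{defin}

 Moves preserve the class $[b,f)$, and (C) even preserves the form $b\dlog f$. Each move is given by
 rational functions of $b,f,c_0,\dots,c_{p-1}$ with coefficients in $\mF_p$, and for suitable constant
 values of the $c_l$ it is the identity. The inverse of a move (A) or (B) is a move of the same kind.
 This also holds for (C) if $f\notin F^p$, since then $F^p(g)=F^p(f)$.

 We shall compute in two complete local rings $(A,\gm)$ of characteristic $p$, each equipped with a
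 lattice $\La$ in the space of $1$-forms of its fraction field:
 \begin{align}
  &A=\ka[[t]], && \La=A\dlog t\oplus A\dlog w,\label{A1}\\
  &A=k[[x,y]], && \La=A\dlog x\oplus A\dlog y.\label{A2}
 \end{align}
 Here $[\ka:\ka^p]=p$ and $w\in\ka\setminus\ka^p$. In both cases $d(\gm^i)\subset\gm^i\La$. We write
 $\La^2$ for the second exterior power of $\La$.

\begin{lemma}\label{newton}
 Let $b,f$ be such that $\dlog b,\dlog f$ is a basis of $\La$, and let $\theta\in b\dlog f+b\gm\La$.
 Then $[\theta]=[b',f')$ for some $b'\in b(1+\gm)$ and $f'\in f(1+\gm)$.
\end{lemma}
\begin{proof}
 Let $\theta-b\dlog f=b(\eps_1\dlog b+\eps_2\dlog f)$, where $\eps_1,\eps_2\in\gm^i$ and $i\ge1$.
 Put $b_1=b(1+\eps_2)$ and $f_1=f(1-\eps_1)$. Then
 \[
  \theta-d(b\eps_1)-b_1\dlog f_1=b\,\frac{\eps_1+\eps_2}{1-\eps_1}\,d\eps_1\in b\gm^{2i}\La,
 \]
 and $\dlog b_1,\dlog f_1$ is again a basis. Repeating this step and passing to the limit, we get
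 $\theta=b'\dlog f'+dg$ with $g\in bA$.
\end{proof}

\section{Chains of symbols}
\label{sec2}

 In this section $H=\ka((t))$, where $\ka$ has characteristic $p$, $[\ka:\ka^p]=p$ and $\br\ka=0$.
 We denote by $v$ the valuation of $H$ and use the notation \eqref{A1}. Since $\br A=0$, we have
 $[a,u)=0$ for $a\in A$ and $u\in A^*$. Hence all forms from $A\,dA$ have trivial class. The same is
 true for the forms from $\gm\La$, because $\gm\subset\wp(H)$.

 Suppose that $\dlog g,\dlog f$ is a basis of $\La$, and let $D_g,D_f$ be the dual derivations. They
 do not decrease the valuation. Every $h\in H$ has a unique expansion
 \begin{equation}\label{expand}
  h=\sum_{0\le j,l<p}c_{jl}^p\,g^jf^l,\quad\text{and}\quad v(h)=\min_{j,l} v(c_{jl}^p\,g^jf^l).
 \end{equation}
 The last equality holds since the projections onto the summands are polynomials in $D_g,D_f$ over
 $\mF_p$.

\begin{defin}\label{reduced}
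 A pair $(b,f)$ is \emph{reduced of conductor $s$} if $v(b)=-s<0$ and $\dlog b,\dlog f$ is a basis
 of $\La$.
\end{defin}

\begin{lemma}\label{norm}
 Let $(b,f)$ be reduced of conductor $s$. For $0\ne h=\sum_{j<p}c_jz^j$ put
 $h^\flat=\sum c_j^pb^j$.
 \begin{enumerate}
 \item $\nm_b(h)\in h^\flat(1+\gm)$.
 \item If $0<v(h^\flat)=i<s$, then $\nm_b(1+h)\equiv1+h^\flat\pmod{\gm^{i+1}}$.
 \item $[b,f)\ne0$.
 \end{enumerate}
\end{lemma}
\begin{proof}
 Take a root $z$ of $z^p-z=b$ in an algebraic closure of $H$, so $v(z)=-s/p$. By \eqref{expand},
 $h^p=\sum c_j^p(b+z)^j$ equals $h^\flat$ up to terms of larger valuation. Hence $H(z)$ has degree
 $p$ and $v(h)=\min v(c_jz^j)$. As $\tr h=-c_{p-1}$, we get $v(\tr h)\ge v(h)+(p-1)s/p$. This also
 applies to the powers of $h$. By Newton's identities, the elementary symmetric functions $e_r$ of
 the conjugates of $h$ satisfy
 \[
  v(e_r)\ge r\,v(h)+(p-1)s/p\qquad(0<r<p).
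 \]
 Now (1) follows from the characteristic equation of $h$, and (2) follows from the equality
 $\nm_b(1+h)=1+e_1+\dots+e_{p-1}+\nm_b(h)$. By (1), every non-zero norm $g$ satisfies
 $v(D_fg)>v(g)$. Since $D_ff=f$, the element $f$ is not a norm, which gives (3).
\end{proof}

\begin{lemma}[Cf. \cite{ka1}]\label{swan}
 Let $\theta\in t^{-s}\La$, where $s>0$.
 \begin{enumerate}
 \item If $d\theta\in t^{1-s}\La^2$, then $[\theta]=[\theta']$ for some $\theta'\in t^{1-s}\La$.
 \item Otherwise $[\theta]=[b,f)$ for a reduced pair of conductor $s$. In particular,
 $[\theta]\ne0$.
 \end{enumerate}
\end{lemma}
\begin{proof}
 Write $\theta\equiv t^{-s}(a_1\dlog t+a_2\dlog w)$ modulo $t^{1-s}\La$, where $a_1,a_2\in\ka$. The
 changes made below preserve $[\theta]$ and preserve $d\theta$ modulo $t^{1-s}\La^2$.

 Let $p\nmid s$. Adding $d(t^{-s}a_1/s)$, we make $a_1=0$. If now $a_2=0$, we are in case (1).
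 Otherwise Lemma~\ref{newton} applies to the pair $(t^{-s}a_2,w)$, and we are in case (2).

 Let $p\mid s$ and $a_2=\sum c_l^pw^l$. The forms $t^{-s}c_l^pw^l\dlog w$ with $l\ne0$ are exact, and
 $t^{-s}c_0^p\dlog w$ can be replaced by $t^{-s/p}c_0\dlog w$. So we make $a_2=0$. If $a_1\in\ka^p$,
 it is removed in the same way. Otherwise Lemma~\ref{newton} applies to the pair $(t^{-s}a_1,t)$.
\end{proof}

\begin{corol}\label{generic}
 Every class in $\br(H)[p]$ is a symbol $[b,f)$, where $b$ and $f$ can be chosen in any given dense
 subfield of $H$.
\end{corol}
\begin{proof}
 By Lemma~\ref{swan}, the class is either a symbol or is represented by $a_1\dlog t+a_2\dlog w$ with
 $a_i\in A$. In the latter case it equals $[a_1,t)$. A small change of $b$ and $f$ changes $b\dlog f$
 by a form from $\gm\La$.
\end{proof}

\begin{prop}\label{chain}
 If $[b,f)=[b',f')$ in $\br H$, then a finite sequence of moves takes $(b,f)$ to $(b',f')$.
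\end{prop}
\begin{proof}
 If the class is zero, the criteria \eqref{crit1} and \eqref{crit2} give the chain $(b,f)$, $(b,1)$,
 $(b',1)$, $(b',f')$. So let it be non-zero. Then all moves that occur are invertible, and we may
 apply them to both pairs. It is enough to reach the situation where
 \begin{equation}\label{goal}
  [b'-b,f)=0.
 \end{equation}
 Indeed, then a move (B) leads to $(b',f)$ and a move (A) leads to $(b',f')$.

 \emph{Step 1: reduction.} Expand $f$ as in \eqref{expand} with respect to $t,w$. Subtracting the
 summand which lies in $H^p$ is a move (C), after which $\dlog f\notin\gm\La$. Choose $g$ such that
 $\dlog g,\dlog f$ is a basis of $\La$. If $v(b)<0$ and $(b,f)$ is not reduced, then
 $v(D_gb)>v(b)$. So $b$ equals $\sum c_l^pf^l$ up to terms of larger valuation, and
 $v(c_0)>v(b)$. Hence a move (B) increases $v(b)$. Thus we may suppose that each of the two pairs is
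 reduced or has its first entry in $A$.

 Let $b,b'\in A$. As the class is non-zero, $v(f)$ and $v(f')$ are prime to $p$. By moves (C) with
 $g=c^pf^l$ we make $v(f)=v(f')=1$. Then $[b',f')=[b',f)$, which gives \eqref{goal}.

 Otherwise apply Lemma~\ref{swan}\,(2) to the form $b'\dlog f'-b\dlog f$, whose class is zero. It
 shows that both pairs are reduced of the same conductor $s$ and that
 \begin{equation}\label{lead}
  db\wedge\dlog f\equiv db'\wedge\dlog f'\pmod{t^{1-s}\La^2}.
 \end{equation}
 The congruence remains true after any moves which leave the pairs reduced of conductor $s$.

 \emph{Step 2: leading terms.} We arrange that $b'/b$ and $f'/f$ lie in $1+\gm$.

 Let $p\nmid s$. Since $\nm_b(cz^j)=c^pb^j$, moves (A) make $f$ and $f'$ units. The pairs remain
 reduced, so the residues $\bar f,\bar f'$ are not in $\ka^p$. As $\ka=\ka^p(\bar f)$, a move (C), in
 which $g$ and $g'$ are units, makes $\bar f=\bar f'$. Now
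 $db\wedge\dlog f\equiv-sb\dlog t\wedge\dlog f$, so \eqref{lead} gives $b'/b\in1+\gm$.

 Let $p\mid s$, $b=t^{-s}u$ and $b'=t^{-s}u'$. Then $\bar u\notin\ka^p$, and $v(f),v(f')$ are prime
 to $p$. As above, we make $v(f)=v(f')=1$. Since $\ka=\ka^p(\bar u)$, Lemma~\ref{norm}\,(1) shows
 that every element of $\ka^*$ is the residue of a norm. So a move (A) makes $f'/f\in1+\gm$. Now
 \eqref{lead} gives $\bar u'-\bar u\in\ka^p$, and a move (B) makes $\bar u=\bar u'$.

 \emph{Step 3: higher terms.} Write $b'=b+\be$ and $f'=f(1+\eps)$. Suppose that
 \begin{equation}\label{level}
  v(\be)\ge i-s\quad\text{and}\quad v(\eps)\ge i,
 \end{equation}
 where $0<i<s$. We show how to pass from $i$ to $i+1$.

 Let $\mu=c^pb^jf^l$, where $0<l<p$ and $v(\mu)\ge i-s$. Choose $r$ with $rl\equiv j\pmod p$. Then
 $\mu\in H^p\cdot(fb^r)^l$, so moves (A), (B), (A) give
 \[
  (b,f)\mapsto(b,fb^r)\mapsto(b+\mu,fb^r)\mapsto\big(b+\mu,\,f(1+\mu/b)^{-r}\big).
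 \]
 This multiplies $b$ and $f$ by elements of $1+\gm^i$, so \eqref{level} is preserved and the other
 monomials in the expansion of $\be$ only change modulo $t^{i-s+1}A$. After finitely many such steps
 we get $\be\in H^p(b)+t^{i-s+1}A$.

 The form $\theta=b'\dlog f'-b\dlog f$ is congruent to $\be\dlog f+b\,d\eps$ modulo
 $t^{i-s+1}\La$, and $[\theta]=0$. By Lemma~\ref{swan}\,(2), $d\theta\in t^{i-s+1}\La^2$, that is,
 \[
  D_b\be+bD_f\eps\in t^{i-s+1}A.
 \]
 Modulo $t^{i-s+1}A$, the first summand only contains monomials with $l=0$, and the second one only
 contains monomials with $l\ne0$. So each of them lies in $t^{i-s+1}A$. Therefore
 $\eps\equiv h^\flat\pmod{\gm^{i+1}}$ for some $h$, and $\be\equiv c^p\pmod{t^{i-s+1}A}$ for some
 $c$, where $v(c)\ge(i-s)/p>i-s$. If $v(\eps)=i$, multiply $f$ by $\nm_b(1+h)$. Then add $c^p-c$ to
 $b$. By Lemma~\ref{norm}\,(2), we obtain \eqref{level} for $i+1$.

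 Thus we reach \eqref{level} with $i=s$. If $p\nmid s$, then $\be\in A$ and $f\in A^*$, so
 $[\be,f)=0$. If $p\mid s$, write $\eps=t^s\eps_0$. The form
 $b'\dlog(1+\eps)=b't^s(1+\eps)^{-1}d\eps_0$ lies in $A\,dA$, so $[\be,f)=[\theta]=0$. In both cases
 \eqref{goal} holds.
\end{proof}

\section{Equal characteristic case}
\label{sec3}

 Until Theorem~\ref{equal}, $R$ is a complete surface germ of characteristic $p$. It contains $k$,
 and $[K:K^p]=p^2$. The results of Section~\ref{sec2} apply to the fields $K_\eta$ and $K_{P,\eta}$.
 For $\al\in\br K$ we denote by $\al_\xi$ its image in $\br K_\xi$.

\begin{lemma}\label{almost}
 Let $\al\in\br(K)[p]$ and let $C$ be a component of the closed fibre of a model. There are
 $b\in K$ and $f\in K^*$ such that $\al_\xi=[b,f)$ for the generic point $\xi$ of $C$ and for all but
 finitely many closed points $\xi\in C$.
\end{lemma}
\begin{proof}
 Corollary~\ref{generic} gives $b,f$ for the generic point. The class $\al-[b,f)$ then extends to an
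 open neighbourhood of this point. It remains to use that $\br\hO_P=\br k=0$ for a closed point $P$.
\end{proof}

\begin{prop}[Cf. \cite{ka2}]\label{clean}
 For every $\al\in\br(K)[p]$ there is a model such that $\al_P$ is a symbol for every closed point
 $P$.
\end{prop}
\begin{proof}
 Write $\al=[\theta]$ and choose a model on which the poles of $\theta$ lie on a divisor with strict
 normal crossings. By Lemma~\ref{almost}, only finitely many closed points $P$ have to be treated.
 At such a point there are parameters $x,y\in\kO_P$ for which $\theta\in\La[1/xy]$ in the notation
 \eqref{A2}. Put $X^u=x^iy^j$ for $u=(i,j)\in\mZ^2$. Then
 \[
  \theta=\sum_{u\in S}X^u\la_u,\qquad0\ne\la_u\in k\dlog x\oplus k\dlog y,
 \]
 where the set $S\subset\mZ^2$ is bounded below.

 We first bring $\theta$ to a \emph{normal form} without changing its class over $K_P$. The terms
 with $u\in\mN^2$ can be dropped, as $\wp(A)=A$. The terms with $u\in p\mZ^2$ add up to
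 $a_1^p\dlog x+a_2^p\dlog y$, which can be replaced by $a_1\dlog x+a_2\dlog y$. Every remaining
 exponent has a negative coordinate, so after finitely many such replacements
 $S\cap p\mZ^2=\emptyset$. The sum of the closed terms is now exact, and we drop it. As a result,
 $d(X^u\la_u)\ne0$ for all $u\in S$. We may suppose that $S\ne\emptyset$.

 Note the following consequence of Lemma~\ref{newton}.
 \begin{itemize}
 \item[$(*)$] If $\theta\in X^u\La$ and $d\theta$ generates $X^u\La^2$, then $[\theta]$ is a symbol.
 \end{itemize}
 Indeed, $\theta\equiv X^u\la$ modulo $X^u\gm\La$, where $\la$ has constant coefficients and
 $\dlog X^u\wedge\la\ne0$. So $\la=c\dlog f+c'\dlog X^u$ with $f\in\{x,y\}$ and $c\ne0$. The lemma
 applies to the form $\theta-d(c'X^u)$ and the pair $(cX^u,f)$.

 Take the toric modification in the coordinates $x,y$ given by a regular subdivision of the normal
 fan of the Newton polygon of $S$. It is a composition of blow-ups of closed points. At each of its
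 torus-fixed points $(*)$ applies, with $u$ a vertex of the polygon. Any other point $Q$ over $P$
 lies on the curve which corresponds to a primitive weight $\nu$ with positive coordinates. Choose a
 basis $t,z$ of the group of monomials such that $\nu(t)=1$ and $\nu(z)=0$. Then $Q$ is given by
 $t=0$, $z=z_0\in k^*$, and
 \[
  \theta\in t^{-s}(\hO_Q\dlog t+\hO_Q\,dz),\qquad
  d\theta\in t^{-s}\big(g(z)+t\hO_Q\big)\dlog t\wedge\dlog z.
 \]
 Here $s=-\min\nu(S)$, and $g\ne0$ is a Laurent polynomial whose terms correspond to the points of
 $S$ on the face defined by $\nu$. Let $\mu$ be the order of $g$ at $z_0$. We say that $Q$ has
 \emph{type} $(\mu,s)$. Only finitely many points $Q$ have $\mu>0$, and $\mu$ does not exceed the
 lattice length of the face.

 If $s\le0$, then $\al_Q=0$. Let $s>0$, and take the normal form of $\theta$ at $Q$ in the parameters
 $t$ and $z-z_0$. All terms with $j=0$ are multiples of $\dlog t$, hence closed, so they disappear.
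 The terms of $d\theta$ with $i=-s$ do not change. So the new set $S$ lies in the region $i\ge-s$,
 $j\ge1$, and its lowest point on the line $i=-s$ is $(-s,\mu+1)$. If $\mu=0$, then $(*)$ applies at
 $Q$. If $\mu>0$, we repeat the toric construction at $Q$. The compact faces of the new polygon have
 total height at most $\mu$, so the new points have types $(\mu',s')$ with $\mu'\le\mu$. If
 $\mu'=\mu$, the face starts at $(-s,\mu+1)$ and has a primitive direction $(r,-1)$ with $r\ge1$.
 Then $\nu=(1,r)$ and $s'=s-r(\mu+1)<s$. Thus the type decreases lexicographically, and the process
 stops after finitely many blow-ups.
\end{proof}

\begin{theorem}\label{symbol}
 If $R$ is a complete surface germ of characteristic $p$, every class $\al\in\br(K)[p]$ is a symbol.
\end{theorem}
\begin{proof}
 Take a model $Y$ from Proposition~\ref{clean}. Let $C_i$ be the components of $E$, $\eta_i$ their
 generic points and $\kI$ the ideal sheaf of $E$. Choose pairs $(b_i,f_i)$ over $K$ by
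 Lemma~\ref{almost}. Let $\Sigma$ be a finite set of closed points, containing the singular points of
 $E$, such that $\al_P=[b_i,f_i)$ for all $P\in C_i\setminus\Sigma$.

 \emph{Step 1.} For $P\in\Sigma$ there is a presentation $\al_P=[b_P,f_P)$ such that
 \begin{equation}\label{match}
  v_{\eta_i}(b_P-b_i)>0\quad\text{whenever } P\in C_i.
 \end{equation}
 To see it, start with any presentation $(b,f)$ over $K_P$. For each $C_i$ containing $P$,
 Proposition~\ref{chain} gives a sequence of moves over $K_{P,\eta_i}$ from $(b,f)$ to $(b_i,f_i)$.
 Write these sequences one after another and regard their parameters as variables. Over
 $K_{P,\eta_i}$ give the parameters of the $i$-th sequence their actual values, and choose the other
 parameters so that the corresponding moves are identities. By weak approximation, there are
 parameters in $K_P$ which are close to these values for all $i$ at once. They define a sequence of
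 moves over $K_P$, and by continuity its result $(b_P,f_P)$ satisfies \eqref{match}.

 \emph{Step 2.} For $P\in\Sigma$ there is $a_P\in K$ such that $b_P-a_P\in\kI\hO_P$. Indeed, by
 Lemma~\ref{local}\,(1), $gb_P\in\hO_P$ for some non-zero $g\in\kO_P$. Let $t$ generate $\kI_P$ and
 put $B=\kO_P/(gt)$. It is a Cohen--Macaulay ring of dimension one, whose minimal primes correspond
 bijectively to those of its completion $\widehat B$. At each minimal prime the image of $gb_P$ comes
 from the localization of $B$. For a horizontal prime this holds because the two localizations
 coincide, and for $\eta_i$ it holds by \eqref{match}. So the image of $gb_P$ in $\widehat B$ belongs
 to the total ring of fractions of $B$. By faithful flatness it belongs to $B$, which is our claim.

 For $P\in C_i\setminus\Sigma$ put $a_P=b_i$ and $f_P=f_i$. Then $\al_P=[a_P,f_P)$ for every closed
 point $P$, and $a_P\equiv b_i\pmod{\kI_{\eta_i}}$ if $P\in C_i$.

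 \emph{Step 3.} Let $Z$ be the subgroup of $\bigoplus_\xi K/\kI_\xi$, the sum over the points of
 codimension one, defined by the following condition: for each closed point $P$ the components at all
 $\xi$ specializing to $P$ are represented by one element of $K$. The Cousin resolution of $\kI$
 identifies $\rH^1(Y,\kI)$ with the cokernel of $K\to Z$. A horizontal point specializes to only one
 closed point, and there are only finitely many different elements among the $a_P$. Hence they
 define an element $a\in Z$.

 Raising to the $p$-th power induces a $p$-linear operator on the finite dimensional $k$-space
 $\rH^1(Y,\kI)$. As $k$ is algebraically closed, $\wp$ is surjective on this space. So $a=b+\wp(e)$
 for some $b\in K$ and $e\in Z$. It means that
 \[
  a_P-b\in\wp(K)+\kI_P\subset\wp(K_P),\qquad
  b_i-b\in\wp(K)+\kI_{\eta_i}\subset\wp(K_{\eta_i}).
 \]
 Therefore $\al_P=[b,f_P)$ and $\al_{\eta_i}=[b,f_i)$ for all $P$ and $i$. By
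 Lemma~\ref{local}\,(2), the field obtained by adjoining a root of $z^p-z=b$ splits $\al$. So $\al$
 is a symbol.
\end{proof}

\begin{theorem}\label{equal}
 If a surface germ $R$ contains a field, every division algebra over $K$ is cyclic.
\end{theorem}
\begin{proof}
 A tensor product of cyclic algebras of coprime degrees is cyclic. So, by Theorem~\ref{tame}, we only
 have to consider a division algebra $\Delta$ of period $p^n$, where $p$ is the characteristic of $K$.

 Let first $R$ be complete and $\al$ be the class of $\Delta$. By Theorem~\ref{symbol},
 $p^{n-1}\al$ is split by a field $K(f^{1/p})$, which is again the fraction field of a complete
 surface germ. By induction, $\al$ is split by a purely inseparable extension $L$ of degree at most
 $p^n$. Since the period is $p^n$, both $[L:K]$ and the degree of $\Delta$ equal $p^n$.

 We claim that $L/K$ is a simple extension. Otherwise $[L:KL^p]\ge p^2$. As $[L:L^p]=p^2$, this gives
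 $K\subset L^p$ and $[L^p:K]=p^{n-2}$. The Frobenius endomorphism of $K$ acts on $\br K$ as
 multiplication by $p$, so the isomorphism $L\to L^p$ takes $\al_L=0$ to $(p\al)_{L^p}$. Thus a class
 of period $p^{n-1}$ is split by an extension of degree $p^{n-2}$, which is impossible. Now we apply
 Albert's theorem \cite[Chapter~VII]{alb}: an algebra of degree $p^n$ which is split by a simple
 purely inseparable extension of degree $p^n$ is cyclic.

 In general, let $\widehat K$ be the fraction field of the completion of $R$. By Artin approximation
 \cite{pop}, a finite system of polynomial equations and inequations over $K$ which is solvable in
 $\widehat K$ is solvable in $K$. Hence $\Delta\otimes_K\widehat K$ has no zero divisors, and it is
 cyclic by the case just treated. A division algebra of degree $d$ is cyclic if and only if it has
 elements $z$ and $y\ne0$ such that $yzy^{-1}$ is a linear combination of $1,z,\dots,z^{d-1}$ and the
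 elements $y^izy^{-i}$, $0\le i<d$, are distinct. This is a system of the same kind, so $\Delta$ is
 cyclic.
\end{proof}

\section{Mixed characteristic case}
\label{sec4}

 In this section $H$ is a complete discretely valued field of characteristic $0$ whose residue field
 $\ka$ has characteristic $p$, contains $\mF_{p^2}$ and satisfies $[\ka:\ka^p]=p$. We normalize the
 valuation by $v(p)=1$. Fix $x\in\kO_H$ with $\bar x\notin\ka^p$ and a primitive root of unity
 $\ga\in H$ of order $p^2-1$. Let $\kO_0\subset\kO_H$ be the Cohen subring containing $x$, let $H_0$
 be its fraction field and $e=[H:H_0]$. Let $D$ be the derivation of $\kO_0$ with $Dx=x$. It extends
 uniquely to $H$.

 We write $O(p^a)$ for a quantity of valuation at least $a-C$, where the constant $C$ only depends
 on $H$ and $x$. The valuation of a function is the minimum of the valuations of its values.

 Let $G$ be the absolute Galois group of $H$ and $\fC$ be the completion of its algebraic closure.
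 Let $\la:G\to\mQ_p$ be the logarithm of the cyclotomic character $\chi_{\mathrm{cyc}}$. For
 $f\in H^*$ let $\rho_f:G\to\mZ_p(1)$ be a Kummer cocycle of $f$. We need Hyodo's extension of the
 theorem of Tate \cite{ta} to imperfect residue fields. For $[\ka:\ka^p]=p$ it reads as follows.

\begin{theorem}[Hyodo \cite{hy}]\label{hyodo}
 The continuous cohomology $\rH^q(G,\fC(r))$ vanishes unless $(q,r)$ is $(0,0)$, $(1,0)$, $(1,1)$ or
 $(2,1)$. In these cases it has dimension one over $H$ and is generated by $1$, $\la$, $\rho_x$ and
 $\la\cup\rho_x$ respectively. The canonical isomorphism of $\rH^1(G,\fC(1))$ with the space
 $H\,dx$ of continuous differentials takes $\rho_f$ to $\dlog f$, so $\rho_f$ is cohomologous to
 $(Df/f)\,\rho_x$.
\end{theorem}

 Continuous cochains with values in $\fC(r)$ form Banach spaces over $\mQ_p$. We denote their
 differential by $\delta$. By the theorem, the coboundaries have a complement of dimension at most
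 one over $H$ in the cocycles. So the open mapping theorem gives the following estimates.
 \begin{itemize}
 \item[(H1)] If $a\in\fC$ and $v(\sigma a-\chi_{\mathrm{cyc}}(\sigma)a)\ge N$ for all $\sigma\in G$,
 then $a=O(p^N)$.
 \item[(H2)] If $\xi:G\to\fC$ is a cochain with $v(\delta\xi)\ge0$, then $\xi=c\la+\delta a+O(1)$ for
 some $c\in H$ and $a\in\fC$.
 \item[(H3)] If $c\in H$ and one of the cocycles $c\la$, $c\la\cup\rho_x$ is the sum of a coboundary
 and a cochain which is $O(1)$, then $c=O(1)$.
 \end{itemize}

\begin{defin}\label{weight}
 Let $\chi\in\rH^1(H,\mQ_p/\mZ_p)$ and let $\tilde\chi:G\to\mQ_p$ be a continuous lifting of $\chi$.
 An element $c\in H$ is a \emph{weight} of $\chi$ if $\tilde\chi=c\la+\delta a+O(1)$ for some
 $a\in\fC$, with the constant from (H2), which we take to be non-negative.
\end{defin}

 Since $\delta\tilde\chi$ has values in $\mZ_p$, every character has a weight.

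\begin{lemma}\label{relation}
 Let $c_i$ be weights of characters $\chi_i$. If $\sum(\chi_i,f_i)=0$ in $\br H$, then
 $\sum c_i\,Df_i/f_i=O(1)$.
\end{lemma}
\begin{proof}
 The $p$-primary part of $\br H$ is $\rH^2(G,\mQ_p/\mZ_p(1))$, and $(\chi_i,f_i)$ is represented, up
 to a universal sign, by $\tilde\chi_i\cup\rho_{f_i}$. So $\sum\tilde\chi_i\cup\rho_{f_i}$ is the sum
 of a coboundary and a cochain with values in $\mZ_p(1)$. Modulo coboundaries with values in $\fC(1)$
 it equals $\big(\sum c_iDf_i/f_i\big)\la\cup\rho_x+O(1)$. It remains to apply (H3).
\end{proof}

 The next result says that weights are almost constant. For absolutely unramified fields the
 characters themselves were described by Kurihara \cite{ku}.

\begin{prop}\label{constant}
 If $c$ is a weight of a character $\chi$, then $Dc=O(1)$.
\end{prop}
\begin{proof}
 Choose $r_0$ such that $\partial=p^{r_0}D$ maps $\kO_H$ into $p^2\kO_H$. Put $B=\kO_H[[T]][1/p]$.
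 There are two ring homomorphisms $H\to B$, the inclusion and $\exp(T\partial)$. Let $\chi$ have
 order $p^N$ and let $\eps\in\rH^1(\spec B,\mZ/p^N)$ be the difference of its two inverse images. The
 restriction of $\eps$ to $T=0$ is zero.

 Let $H'=H(\mu_{p^N})$ and $B'=B\otimes_HH'=\kO_{H'}[[T]][1/p]$. This ring is factorial, and its
 group of units is $H'^*\times U$, where $U=1+T\kO_{H'}[[T]]$. By Kummer theory, the inverse image of
 $\eps$ on $B'$ is given by an element $u\in U$. As $\eps$ is defined over $B$, we have
 $\sigma(u)\equiv u^{\chi_{\mathrm{cyc}}(\sigma)}$ modulo $U^{p^N}$ for all $\sigma\in G$. Write
 $u^{-1}du/dT=\sum a_jT^j$. Then $\sigma a_j\equiv\chi_{\mathrm{cyc}}(\sigma)a_j\pmod{p^N}$, so
 $a_j=O(p^N)$ by (H1). Hence there is an integer $r\ge1$, independent of $\chi$, such that
 \[
  \log u(p^rT)=\sum_j\frac{a_j\,p^{r(j+1)}}{j+1}\,T^{j+1}\in p^{N+2}\kO_{H'}[[T]].
 \]
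 So $u(p^rT)$ is a $p^N$-th power. Thus the inverse image of $\eps$ under $T\mapsto p^rT$ vanishes on
 $B'$, and therefore comes from a character of $\gal(H'/H)$. It is trivial at $T=0$, so it is zero.
 Evaluating it at $T=p$, we see that $\chi$ is invariant under the automorphism
 $\tau=\exp(p^{r+1}\partial)$ of $H$.

 Extend $\tau$ to an isometry of $\fC$. It normalizes $G$ and acts isometrically on cochains. This
 action fixes $\la$ and takes $\tilde\chi$ to another lifting of $\chi$. So $(\tau c-c)\la$ is the
 sum of a coboundary and $O(1)$, whence $\tau c-c=O(1)$ by (H3). Finally, $\tau-1$ is the composition
 of $p^{r+1}\partial$ with the isometry $\sum_{j\ge0}(p^{r+1}\partial)^j/(j+1)!$ of $H$. Hence
 $Dc=O(1)$.
\end{proof}

 We also need a lifting of the Cartier operator. Let $\vi$ be the lifting of Frobenius to $\kO_0$
 such that $\vi(x)=x^p$. Every $h\in\kO_0$ is uniquely written as $\sum_{i=0}^{p-1}x^i\vi(h_i)$ with
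 $h_i\in\kO_0$. Put $\psi h=h_0$ and extend $\psi$ to $H_0$ by linearity over $\mQ_p$.

\begin{lemma}\label{cartier}
 \begin{enumerate}
 \item $\psi D=pD\psi$.
 \item Let $w,h\in\kO_0$ and $Dw\in p^M\kO_0$, where $M\ge1$. Then $w\equiv\vi(\psi w)$ and
 $\psi(wh)\equiv\psi(w)\psi(h)$ modulo $p^M$, while $D\psi w\in p^{M-1}\kO_0$.
 \item If $g\in\kO_0^*$, then $\psi(Dg/g)=Dg_1/g_1$ for a unit $g_1\equiv g\pmod p$. For $g=x-1$ one
 has $\psi(Dg/g)=Dg/g$.
 \item Let $f\in H^*$ and $M\in\mN$. Then $e\,Df/f=p^aDg/g+Dy$, where $a\in\mN$, $g\in\kO_0^*$,
 $y\in H$, $y=O(1)$, and either $\bar g\notin\ka^p$ or $a\ge M$.
 \end{enumerate}
\end{lemma}
\begin{proof}
 We have $D\vi=p\vi D$, since both sides are $\vi$-derivations with the same value at $x$. Hence
 $D(x^i\vi(h_i))=x^i\vi(ih_i+pDh_i)$. This gives (1). It also gives (2), because $i+pD$ is invertible
 on $\kO_0$ for $0<i<p$.

 The trace of $\kO_0$ over $\vi(\kO_0)$ is $p\vi\psi$. Write the norm of $g$ as $\vi(g_1)$. Then
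 $\bar g_1=\bar g$, and the trace of $Dg/g$ equals $D\vi(g_1)/\vi(g_1)=p\vi(Dg_1/g_1)$. The norm of
 $x-1$ is $\pm(x^p-1)$. This proves (3).

 For (4), write $f^e=p^ju$, where $u$ is a unit. Choose $a$ and $g$ as required and such that
 $\bar u=\bar g^{p^a}$. Then $y=\log(u/g^{p^a})$ will do, since the logarithm is bounded on the
 principal units of $H$.
\end{proof}

\begin{prop}\label{approx}
 Let $\om=1+\ga x/(x-1)$. If $n$ is large enough, there are no $c\in H$ and $f\in H^*$ such that
 \[
  v(\om-c\,Df/f)\ge n\quad\text{and}\quad v(Dc)\ge n.
 \]
\end{prop}
\begin{proof}
 Suppose that they exist. Let $m\in\mN$ be the least number such that $u=p^mc\in\kO_H$. Note that we
 have no bound for $m$. Write $e\,Df/f=p^aDg/g+Dy$ as in Lemma~\ref{cartier}\,(4), with $M=n+m$.

 We first show that $p^a=O(p^m)$. We may suppose that $m>0$ and $\bar g\notin\ka^p$. Then $v(u)<1$.
 As $\om$ is a unit, $Df/f=O(p^m)$. The trace $\tr:H\to H_0$ commutes with $D$, so
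 $ep^aDg/g+D\tr y=O(p^m)$. Apply $\psi^m$. By Lemma~\ref{cartier}\,(1), the second summand becomes
 $O(p^m)$. By Lemma~\ref{cartier}\,(3), $\psi^m(Dg/g)$ is a unit. This proves the claim.

 Since $cDy=p^{-m}D(uy)-yDc$, we have
 \[
  e\om=p^{a-m}u\,Dg/g+p^{-m}D(uy)+O(p^n).
 \]
 If $a\ge n+m$, the first summand is $O(p^n)$. In this case we replace its coefficient by $0$ and $g$
 by $x$. So in all cases $\bar g\notin\ka^p$, the coefficient of $Dg/g$ is $O(1)$, and its derivative
 is $O(p^{n+m})$. Now take the trace and multiply by a fixed non-zero rational number to clear the
 denominators. We obtain $w,z\in\kO_0$ such that
 \[
  p^t\om\equiv w\,Dg/g+p^{-m}Dz\pmod{p^{n'}\kO_0},\qquad Dw\in p^{n'+m}\kO_0,
 \]
 where $t\in\mN$ and $n-n'$ only depend on $H$ and $x$. Let $n$ be so large that $n'\ge2t+3$.

 Apply $\psi^j$, where $j=m+t+1$. The term with $Dz$ becomes divisible by $p^{t+1}$. Using
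 Lemma~\ref{cartier}\,(2) $j$ times, we get
 \[
  p^t\psi^j\om\equiv\psi^j(w)\,\psi^j(Dg/g)\pmod{p^{t+1}},\qquad D\psi^jw\in p^{t+2}\kO_0.
 \]
 Every $\psi^i(Dg/g)$ is congruent modulo $p$ to the unit $Dg/g$. Hence $\psi^jw=p^tw_1$, where
 $w_1\in\kO_0$ and $Dw_1\in p^2\kO_0$. Put $w_2=\psi w_1$. By Lemma~\ref{cartier}\,(2), both
 $\bar w_1$ and $\bar w_2$ lie in $\ka^p$, and
 \[
  \psi^j\om\equiv w_1\,Dg/g,\qquad\psi^{j+1}\om\equiv w_2\,Dg/g\pmod p.
 \]
 On the other hand, Lemma~\ref{cartier}\,(3) gives $\psi^i\om=1+\ga_ix/(x-1)$, where $\ga_i=\ga$ for
 even $i$ and $\ga_i=\ga^p$ for odd $i$. These elements are units. Dividing one congruence by the
 other, we find that
 \[
  \frac{(1+\bar\ga_j)\bar x-1}{(1+\bar\ga_{j+1})\bar x-1}\in\ka^p.
 \]
 But the derivative of this fraction with respect to $\bar x$ is non-zero, since
 $\bar\ga\ne\bar\ga^p$. This is a contradiction.
\end{proof}

 Let $F=\mQ_p(\ga)\subset H$ be the unramified quadratic extension of $\mQ_p$ and $\sigma$ its
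 non-trivial automorphism. Let $\ell:\gal(\overline F/F)\to F$ be the logarithm of a Lubin--Tate
 character. In the first cohomology of $\gal(\overline F/F)$ with coefficients in the completion of
 $\overline F$, the class of $\ell$ equals that of $\la$ and the class of $\sigma\ell$ is zero
 \cite[Chapter~III, Appendix]{se}. Hence the homomorphism
 \[
  \la'=\tr_{F/\mQ_p}(\ga\ell):\gal(\overline F/F)\to\mQ_p
 \]
 is cohomologous to $\ga\la$. Let $\chi_n$ and $\chi'_n$ be the characters $p^{-n}\la$ and
 $p^{-n}\la'$ taken modulo $\mZ_p$. Their restrictions to $G$ have weights $p^{-n}$ and $p^{-n}\ga$.
 Put
 \begin{equation}\label{class}
  \al_n=(\chi_n,x)+(\chi'_n,x-1).
 \end{equation}

\begin{theorem}\label{noncyc}
 For all sufficiently large $n$, no cyclic extension of $H$ splits the class $\al_n\in\br H$.
\end{theorem}
\begin{proof}
 Suppose that $\al_n=(\chi,f)$. As $\al_n$ is $p$-primary, we can replace $\chi$ by its $p$-primary
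 component. Let $c$ be a weight of $\chi$. Lemma~\ref{relation} and Proposition~\ref{constant} give
 \[
  \om-p^nc\,Df/f=O(p^n),\qquad D(p^nc)=O(p^n).
 \]
 For large $n$ this contradicts Proposition~\ref{approx}.
\end{proof}

\begin{theorem}\label{main}
 Let $R$ be an excellent henselian local domain of dimension two with algebraically closed residue
 field, and let $K$ be its fraction field. The following conditions are equivalent.
 \begin{enumerate}
 \item $R$ contains a field.
 \item Every central division algebra over $K$ is cyclic.
 \item Every class in $\br K$ is split by a cyclic extension of $K$.
 \end{enumerate}
\end{theorem}
\begin{proof}
 Theorem~\ref{equal} shows that (1) implies (2), and (2) evidently implies (3). Suppose that $R$
 contains no field. Then $K$ has characteristic $0$ and $k$ has characteristic $p>0$. We may suppose
 that $R$ is normal. Let $\gp$ be a prime of height one containing $p$ and $H$ be the completion of
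 $K$ at $\gp$. The normalization of $R/\gp$ is an excellent discrete valuation ring with the residue
 field $k$. So its fraction field $\ka$ is imperfect, and the completion $k((t))$ is separable over
 $\ka$. Hence $[\ka:\ka^p]=p$. Choose $x\in R$ with $\bar x\notin\ka^p$.

 As $R$ is henselian, it contains $\ga$ and the henselization of $\mZ[\ga]$ at a prime over $p$. The
 fraction field of this henselization has the same absolute Galois group as $\mQ_p(\ga)$. So $\chi_n$
 and $\chi'_n$ are defined over $K$, and \eqref{class} defines a class in $\br K$. A cyclic splitting
 field over $K$ would give one over $H$. By Theorem~\ref{noncyc}, condition (3) fails.
\end{proof}

\begin{remk}
 The proof gives no explicit value of $n$. It also leaves open whether, in mixed characteristic, a
 division algebra of degree $d$ over $K$ is cyclic when $K$ contains the $d$-th roots of unity.
\end{remk}

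\section{Examples}
\label{sec5}

\begin{exam}\label{ex1}
 Let $k$ be algebraically closed of characteristic $p$ and $W$ be its ring of Witt vectors. Every
 division algebra over $k((t,x))$, or over a finite extension of this field, is cyclic. Replacing
 $k[[t]]$ by $W$, we get the regular ring $R=W[[x]]$, for which the proof of Theorem~\ref{main}
 applies with $\gp=(p)$ and the coordinate $x$. Thus for large $n$ the division algebra of the class
 \eqref{class} is not cyclic, and neither is any matrix algebra over it. This class extends to
 $R[1/px]$, so its ramification lies on two regular curves which meet transversally.
\end{exam}

\begin{exam}\label{ex2}
 Let $F$ be the maximal unramified extension of $\mQ_p$. By the theorems of Lang \cite{la}, $F$ is a
 $C_1$ field and $F(x)$ is a $C_2$ field. The completion of $F(x)$ with respect to the Gauss valuation
 has the residue field $\overline{\mF}_p(x)$, so Theorem~\ref{noncyc} applies to it. Hence for large
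 $n$ the class $\al_n\in\br F(x)$, which is unramified on the projective line outside $0$, $1$ and
 $\infty$, has no cyclic splitting field.
\end{exam}

\end{document}
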